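\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Resonant vortex annuli, a cascade of instabilities, and non-uniqueness for the unforced Euler equation with $L^p$ vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
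\maketitle

\begin{abstract}
Weak solutions of the Euler equation with more than $\frac13$ of a derivative conserve energy. We show that they need not be determined by their initial data, even in two dimensions and with no external force. On the plane, the disc and the square torus we construct a steady radial vorticity, smooth away from the origin and lying in $L^p$ for every $p<\infty$, from which a continuum of solutions departs. All of them preserve the distribution of the vorticity. This removes the force from Vishik's non-uniqueness theorem and shows that Yudovich's uniqueness theorem fails for every finite $p$. Among radial vortices we find the exact threshold: the bound $\|\omega_0\|_{L^p}\lesssim\Theta(p)$ guarantees uniqueness if and only if $\int^\infty dp/\Theta(p)=\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider the incompressible Euler equation on a surface $M$, written for the vorticity $\omega=\curl u$:
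\begin{equation}\label{eq:Euler}
\left\{\begin{array}{rll}
\partial_t\omega+\Div(u\,\omega)&=0&\text{ in }M\\
\Div u&=0&\text{ in }M\\
\langle u,\nu\rangle&=0&\text{ on }\partial M
\end{array}\right.
\end{equation}
Here $\nu$ is the unit normal, and there is no external force.

The positive half of Onsager's conjecture gives one sense in which a rough solution behaves like a classical one: it conserves energy once it has enough regularity, the threshold being $\frac13$ of a derivative. This was proved on the torus in \cite{CET94}, on closed manifolds in \cite{IO16}, and on manifolds with boundary in \cite{Huy20}. The exponent cannot be lowered \cite{Ise18}. It is natural to ask whether solutions above the threshold also have the more basic property of classical solutions, that of being determined by their initial data.

In two dimensions this question goes back to Yudovich. Global solutions exist for vorticity in $L^p$, $p>1$ \cite{DM87}. For large $p$ their velocity is almost Lipschitz, far above Onsager's threshold. Yudovich proved uniqueness for bounded vorticity \cite{Yud63}, and later for $\|\omega\|_{L^p}\lesssim\Theta(p)$ with $\int^\infty dp/(p\,\Theta(p))=\infty$ \cite{Yud95}. Whether uniqueness holds for finite $p$ has remained a central problem of the subject.

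The closest earlier result is due to Vishik \cite{Vis18} (see also \cite{ABC24,CFMS25}). For each $p\in(2,\infty)$ he found two solutions with vorticity in $L^1\cap L^p$, driven by the same singular \emph{force}. Without a force, convex integration gives non-uniqueness for vorticity in $L^{1,\infty}$ \cite{BC23}, in Hardy spaces below $L^1$ \cite{BM24}, and in $L^p$ with $p$ very close to $1$ \cite{BCK24}. In \cite{Men24} the datum has $L^p$ vorticity but the solutions are not controlled in that class, and \cite{BS21} gives numerical evidence for a self-similar scenario. We know of no earlier unforced example with $p>2$.

Vishik's force serves to maintain one unstable vortex whose size grows from zero. We use instead infinitely many concentric unstable annuli, whose radii $r_n$ tend to zero and whose vorticities $w_n$ tend to infinity. Their sum is steady, so no force is needed. A disturbance of annulus $n$ grows at a rate proportional to $w_n$, and its far field disturbs annulus $n-1$. If this hand-over never fails, a disturbance travels from infinitely small scales to a fixed scale in a time comparable to $\sum_n w_n^{-1}\log(r_n/r_{n+1})$, which can be finite. The picture is Lorenz's inverse cascade of errors \cite{Lor69}. An inverse cascade of a different kind gives non-uniqueness for the Navier--Stokes equation in \cite{CP25}.

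The obstacle is that an annulus cannot be followed once its instability has saturated. It keeps acting on its neighbour, and could in principle undo what it did earlier. We overcome this by making neighbouring annuli \textbf{nearly resonant}: $w_{n}=(1+\delta)w_{n-1}$ with $\delta$ small. The effect of annulus $n$ then accumulates coherently during its linear phase, and is amplified by a factor $1/\delta$. Nothing that happens afterwards is large enough to cancel it.

The linear instability of a single annulus is classical \cite{MT67}. We control its nonlinear errors by angular momentum, as in the stability theory of circular patches \cite{WP85,SV09}. The use of a discrete rotational symmetry to remove the lowest multipoles is also familiar from \cite{Vis18,EJ20}.

\subsection{Main result}

Let $M$ be the plane $\R^2$, the closed unit disc $\D$, or the square torus $\T^2=\R^2/(4\mathbb Z)^2$.

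A \textbf{weak solution} is a weakly continuous map $\omega:[0,\infty)\to L^p(M)$, for some $p>2$, which satisfies (\ref{eq:Euler}) in the sense of distributions, with $u$ given by the Biot--Savart law of $M$. On $\T^2$ we require $\omega$ and $u$ to have mean zero. On $\R^2$ we require the support of $\omega$ to stay bounded on bounded time intervals.

A \textbf{radial vortex} is a radial function in $L^p$, $p>2$, supported in $\{|z|\le\frac14\}$, with mean zero if $M=\T^2$. Every radial vortex is a steady weak solution.

Throughout, $\Theta:[1,\infty)\to[1,\infty)$ is a nondecreasing function.

\begin{thm}\label{thm:main}
Assume $\int_1^\infty dp/\Theta(p)<\infty$. There is a radial vortex $\bar\omega$, smooth away from the origin, with
\begin{equation}\label{eq:class}
\sup_{p\ge2}\frac{\|\bar\omega\|_{L^p}}{\Theta(p)}<\infty,
\end{equation}
and a weak solution $\omega$ with $\omega(0)=\bar\omega$, such that:
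\begin{enumerate}
\item $\omega(t_n)$ is not radial, for a sequence of times $t_n\downarrow0$. In particular, $\omega$ is not the steady solution.
\item $\omega\in C([0,\infty);L^p)$ for all $p<\infty$, and each $\omega(t)$ has the same distribution function as $\bar\omega$.
\item $\omega$ is the limit of smooth solutions of (\ref{eq:Euler}), in $C([0,T];L^p)$ for all $T,p<\infty$.
\end{enumerate}
One can take $\bar\omega$ to have mean zero, and then the energy of $\omega$ is finite and constant. If $M\neq\T^2$, one can instead take $\bar\omega\ge0$.
\end{thm}

For example, $\Theta(p)=p^{1+\gamma}$ with $\gamma>0$ gives a datum with $|\bar\omega(z)|\le C\log^{1+\gamma}(2/|z|)$. The condition on $\Theta$ is exactly the right one for radial vortices.

\begin{thm}\label{thm:unique}
Assume $\int_1^\infty dp/\Theta(p)=\infty$. If a radial vortex $\bar\omega$ satisfies (\ref{eq:class}), then the steady solution is the only weak solution with datum $\bar\omega$.
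\end{thm}

Theorem \ref{thm:unique} is a short application of Yudovich's energy method; see \cite{DIS23} for weak-strong uniqueness in the exponential class, which corresponds to $\Theta(p)=p$. We include it to show that Theorem \ref{thm:main} is sharp.

\begin{cor}\label{cor:onsager}
Let $k\ge2$. On $\T^k$ and on $\D\times\T^{k-2}$ there is a velocity field which is the initial datum of a continuum of weak solutions of the unforced Euler equation. They lie in $L^\infty_tC^{0,\alpha}$ for every $\alpha<1$, and have the same constant energy.
\end{cor}

So the regularity which gives energy conservation in \cite{CET94,IO16,Huy20} does not give uniqueness, and neither does any H\"older regularity below Lipschitz.

\begin{rem}
For data which are not radial, a gap of one power of $p$ remains between \cite{Yud95} and Theorem \ref{thm:main}. In particular, we do not decide uniqueness for vorticity in $\mathrm{BMO}$. The proof also uses the invariance of $M$ under a quarter turn.
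\end{rem}

\subsection{Outline of the paper}

In Section \ref{sec:main} we define the vortex and deduce Theorem \ref{thm:main} from a cascade estimate for smooth solutions. We then prove that estimate by induction over the annuli, and finish with Theorem \ref{thm:unique}. The induction uses only a few differential inequalities for a single annulus. Their proof is independent of the rest, and is given in Appendix \ref{sec:local}.

\section{Common notation}

\begin{itemize}
\item We identify $\R^2$ with $\mathbb C$ and write $z=|z|e^{i\theta}$. Vector fields are complex-valued, and $z\cdot u=\re(\bar zu)$. Unmarked integrals are with respect to area.
\item $X\lesssim Y$ means $X\le CY$, and $X=O(Y)$ means $|X|\le CY$, with $C$ an \emph{absolute} constant. Such constants never depend on the parameters $\eta,\delta,\Lambda,\eps,\rho$ introduced below.
\item The Biot--Savart operator of the plane is
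\[
Kf(z)=\frac{i}{2\pi}\int\frac{f(\zeta)}{\bar z-\bar\zeta}.
\]
It satisfies $\|Kf\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$.
\item A function is \textbf{symmetric} if $f(iz)=f(z)$.
\item Differential inequalities for quantities which are not smooth in time are meant in integrated form.
\end{itemize}

\section{The uniqueness problem}\label{sec:main}

\subsection{Summary of preliminaries}

We use two classical results.

\begin{fact}[Smooth solutions, see \cite{MP94}]
A smooth compactly supported vorticity, of mean zero if $M=\T^2$, generates a unique global smooth solution of (\ref{eq:Euler}). It is transported by an area-preserving flow. By uniqueness, symmetric data give symmetric solutions.
\end{fact}

\begin{fact}[DiPerna--Lions {\cite[Sections II and IV]{DL89}}]\label{fact:DL}
Let $u$ be bounded, divergence-free and tangent to $\partial M$, with $\nabla u\in L^\infty_tL^2$. If $\omega\in L^\infty_t(L^1\cap L^2)$ is a weakly continuous solution of $\partial_t\omega+\Div(u\omega)=0$, then the distribution function of $\omega(t)$ does not depend on $t$.
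\end{fact}

Symmetry makes distant vorticity act weakly.

\begin{lem}[Multipoles]\label{lem:multipole}
Let $f$ be bounded, symmetric and compactly supported.
\begin{enumerate}
\item If $\supp f\subset\{|\zeta|\le R\}$ and $|z|\ge2R$, then $\big|Kf(z)-\frac{i}{2\pi\bar z}\int f\big|\lesssim R^4|z|^{-5}\|f\|_{L^1}$.
\item If $\supp f\subset\{|\zeta|\ge R\}$ and $|z|\le R/2$, then $|Kf(z)|\lesssim|z|^3R^{-4}\|f\|_{L^1}$.
\item Let $\supp f\subset\{|\zeta|\le\frac14\}$, with $\int f=0$ if $M=\T^2$. On $\{|z|\le\frac12\}$ the velocity of $f$ on $M$ equals $Kf+H$, where $\Div H=0$ and
\[
|H(z)|\lesssim|z|^3\int|\zeta|^4\,|f-f_0|
\]
for every radial $f_0$ supported in $\{|\zeta|\le\frac14\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2), expand the kernel in a geometric series. By symmetry, $\int\zeta^jf=0$ unless $4$ divides $j$.

For (3), $H=0$ on the plane. On the disc, $H(z)=\frac{i}{2\pi}\int\frac{\zeta f(\zeta)}{1-\bar z\zeta}$. On the torus, the Biot--Savart kernel minus $\frac i{2\pi\bar z}$ equals $cz+\overline{k(z)}$, with $c$ constant and $k$ holomorphic on $\{|z|<4\}$. Since $\int f=\int\zeta f=0$, we get $\bar H=k*f$.

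In both cases $\bar H$ is holomorphic on $\{|z|<1\}$, and is a series with bounded coefficients in the moments $\int\zeta^jf$, $j=4,8,\dots$, or their conjugates. Subtracting $f_0$ does not change these moments, so $|H|\lesssim\int|\zeta|^4|f-f_0|$. Finally, $H(iz)=iH(z)$ forces $\bar H$ to vanish to third order at $0$.
\end{proof}

\subsection{The vortex and its approximations}

Let $C_0\ge1$ be the absolute constant of Fact \ref{fact:ring} below, and put $C_*=400C_0$. We fix a small absolute constant $\eta>0$ and set
\begin{equation}\label{eq:constants}
\delta=\eta^2,\qquad\Lambda=C_*\delta^{-3J},\qquad\eps=(\delta/\Lambda)^3,
\end{equation}
where $J$ is the least integer with $(1+\delta)^{-J}\le\delta^3$. Last, we fix $\rho>0$, small in terms of all these numbers. Let
\[
w_m=(1+\delta)^m\quad(m\ge1),\qquad r_0=\rho,\qquad0<r_{m+1}\le\rho\,r_m,\qquad\ell_m=\log\frac{r_m}{r_{m+1}}.
\]
The radii are otherwise arbitrary for now. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1-\eps]$ and $\chi=0$ on $[1+\eps,\infty)$.

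\begin{defn}[Levels and edges]
\textbf{Level} $m\ge1$ consists of two \textbf{edges} $e=(m,\pm)$, with radii $R_{m,-}=r_m$, $R_{m,+}=\sqrt2\,r_m$ and weights $w_{m,\pm}=\pm w_m$. If we want mean zero, we add a level $0$. It has a single edge, of radius $r_0$ and weight $-w_0$, where $w_0r_0^2=\sum_{m\ge1}w_mr_m^2$. If we want nonnegative vorticity, we omit level $0$. In either case we set
\[
\bar g_e(z)=\chi(|z|/R_e),\qquad\bar\omega=\sum_ew_e\bar g_e,\qquad U_m=w_mr_m^6 .
\]
\end{defn}

Thus level $m\ge1$ is a smoothed annulus of vorticity $w_m$, and $U_m$ is the natural size of its fourth moment. We note that $w_0\lesssim\rho^2$ and that $U_{m+1}\le\rho^4U_m$ for every level $m$.

For $N\ge1$ we define a smooth solution $\omega^N$ as follows. We keep the levels $m\le N$, and if level $0$ is present we define $w_0$ by the truncated sum. We put $g_e(0)=\bar g_e$ for all these edges, except that
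\begin{equation}\label{eq:seed}
g_{N,+}(0,z)=\chi\Big(\big(|z|^2/R_{N,+}^2-s\cos4\theta\big)_+^{1/2}\Big),\qquad s=\frac{2\sqrt2\,U_{N+1}}{\eta\,U_N}\le\rho .
\end{equation}
This function is smooth and symmetric, and has the same distribution as $\bar g_{N,+}$. Let $\omega^N$ be the solution with datum $\sum_ew_eg_e(0)$, and let $g_e(t)$ be transported by its flow. Then $\omega^N=\sum_m\omega_m$, where $\omega_m$ is the sum of $w_eg_e$ over the edges of level $m$.

\begin{defn}[Separation]
Let $d_m(t)$ be the maximum of $\big||z|/R_e-1\big|$ over the edges $e$ of level $m$ and the points $z\in\supp\nabla g_e(t)$. Given $1\le n\le N$, let $\cR(t)$ be the radius of the smallest centred disc which contains $\supp g_e(t)$ for all edges of level greater than $n$, with $\cR=0$ if $n=N$. We call the solution \textbf{$n$-separated} if
\[
d_m\le\tfrac1{20}\quad(m\le n),\qquad\cR\le r_n/4 .
\]
\end{defn}

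As long as $d_m\le\frac1{20}$, the difference $f_e=g_e-\bar g_e$ is supported in $\cA_e=\{||z|/R_e-1|\le\frac1{20}\}$. These annuli are disjoint. We measure level $m$ by the quantities
\begin{gather*}
P_e=\int|z|^2f_e,\qquad h_e=\frac1{2\pi}\int e^{4i\theta}f_e,\qquad Q_m=\int z^4\omega_m,\\
A_m=\Big(\frac1{4\pi r_m^4}\sum_{e\text{ in level }m}P_e\Big)^{1/2},\qquad
a_m=\frac{h_{m,+}+ih_{m,-}}{\sqrt2\,r_m^2},\qquad B_m=U_mA_m,\qquad b_m=U_ma_m .
\end{gather*}
We will see that $P_e\ge0$. The number $A_m$ is the relative size of the whole disturbance, and $a_m$ (defined for $m\ge1$) is its unstable component. The numbers $B_m$ and $b_m$ are the same quantities in units which are common to all levels.

\subsection{Proof of non-uniqueness}

The following estimate is the core of the paper. We assume it for the moment.

\begin{prop}[Cascade estimate]\label{prop:cascade}
For every $N$ there are times $0=t_{N+1}<t_N<\dots<t_1$ such that, for $1\le n\le N$,
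\[
\ell_n\le w_n(t_n-t_{n+1})\le54\,\ell_n,
\]
the solution $\omega^N$ is $n$-separated on $[t_{n+1},t_n]$, and $|a_n(t_n)|=\eta$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We choose the radii by
\[
\log\frac1{r_m}=(m+1)\log\frac1\rho+2\int_1^\infty\log^+\frac{w_m}{\Theta(q)}\,dq\qquad(m\ge1).
\]
The integral is finite because $\Theta\to\infty$, and it increases with $m$, so $r_{m+1}\le\rho r_m$. Moreover,
\[
\ell_m\le\log(1/\rho)+2\delta\,|\{q:\Theta(q)\le w_{m+1}\}| .
\]
Summing a geometric series under the integral sign gives
\begin{equation}\label{eq:finite}
\sum_{m\ge1}\frac{\ell_m}{w_m}\lesssim\frac1\delta\log\frac1\rho+\int_1^\infty\frac{dq}{\Theta(q)}<\infty .
\end{equation}
For $p\ge2$, monotonicity of $\Theta$ gives $\log(1/r_m)\ge p\log^+(w_m/\Theta(p))$, that is, $w_m^pr_m\le\Theta(p)^p$. The annuli are disjoint and have area $O(r_m^2)$, so (\ref{eq:class}) holds. Taking $p=\log(1/r_m)$ also gives the pointwise bound $|\bar\omega(z)|\lesssim\Theta(\log(2/|z|))$.

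The data $\omega^N(0)$ converge to $\bar\omega$ in every $L^p$, $p<\infty$, and each $\|\omega^N(t)\|_{L^p}$ is constant in time. So the velocities $u^N$ are uniformly bounded, and the supports of $\omega^N$ stay bounded on bounded time intervals. By the equation, $\partial_t\omega^N$ is bounded in $L^\infty_tW^{-1,p}$. Along a subsequence, $\omega^N$ therefore converges to some $\omega$ weakly in every $L^p$, locally uniformly in time. By compactness of the Biot--Savart operator, $u^N$ converges locally uniformly. Hence $\omega$ is a weak solution with datum $\bar\omega$.

By Fact \ref{fact:DL}, each $\omega(t)$ has the distribution of $\bar\omega$. So for $1<p<\infty$ and $s_N\to t$, the weak convergence $\omega^N(s_N)\rightharpoonup\omega(t)$ comes with convergence of the $L^p$ norms, and is strong. For the same reason $\omega$ is strongly continuous in time. This proves (2) and (3). In the mean-zero case, $u^N\to u$ in $C([0,T];L^2)$, so the energy is finite and constant.

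It remains to prove (1). Write $t_n^N$ for the times of Proposition \ref{prop:cascade}. They satisfy
\[
\frac{\ell_n}{w_n}\le t_n^N\le54\sum_{m\ge n}\frac{\ell_m}{w_m}.
\]
By (\ref{eq:finite}) and a diagonal argument, we may assume $t_n^N\to t_n>0$ for every $n$, with $t_n\to0$.

When the solution is $n$-separated, $\omega^N\mp w_nf_{n,\pm}$ is radial on $\cA_{n,\pm}$. Hence $a_n=\int\phi_n\,\omega^N$, where $\phi_n$ is a fixed function which equals a constant multiple of $e^{4i\theta}$ on each of $\cA_{n,\pm}$ and vanishes elsewhere. In the limit, $|\int\phi_n\,\omega(t_n)|=\eta$. So $\omega(t_n)$ is not radial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:onsager}]
Take $M=\T^2$ or $\D$, and $\omega$ from Theorem \ref{thm:main}. For $\sigma\ge0$, the function $\omega(\max(t-\sigma,0))$ is a weak solution with datum $\bar\omega$. These solutions are distinct, since $\sigma$ is the last time up to which the solution is steady. Their velocities are bounded in $W^{1,p}$ for every $p<\infty$, hence in $C^{0,\alpha}$ for every $\alpha<1$. Extend them independently of the remaining variables.
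\end{proof}

\begin{rem}
On $\R^2$ and $\T^2$, each smooth solution $\omega^N$ is the inviscid limit of the Navier--Stokes solutions with the same datum. So $\omega$ is a vanishing viscosity limit of unforced Navier--Stokes flows, with smooth data converging to $\bar\omega$ in every $L^p$. We make no claim about viscous selection when the datum is held fixed.
\end{rem}

\subsection{Proof of the cascade estimate}

Fix $N$. When the solution is $n$-separated, we call the levels greater than $n$ the \textbf{debris}. We will use nothing about the debris except its size. For $m\le n$, define
\begin{gather*}
D=\cR^4\sum_{l>n}\|\omega_l\|_{L^1},\qquad Z=D+\sum_{m\le n}B_m,\\
F_m=D+\sum_{m<l\le n}B_l+\eps Z,\qquad E_m=A_mB_m+F_m .
\end{gather*}
Here $F_m$ bounds the forcing of level $m$ by the other levels. The outer ones enter only through the small term $\eps Z$. Let
\[
\mu=\frac18+\frac i2,\qquad c_1=\frac{4-i}{16\sqrt2\,\pi},\qquad c_2=\sqrt2\,\pi(4+i),\qquad\text{so that}\quad c_1c_2=\frac{17}{16}.
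\]
We borrow the following from Appendix \ref{sec:local}.

\begin{fact}[Estimates for one level]\label{fact:ring}
There is an absolute constant $C_0$ with the following property. Suppose $\delta\le1$, $\rho\le\eps\le\frac1{100}$, and the solution is $n$-separated. Then for $m\le n$,
\begin{align}
\dot B_m&\le w_m\big(\tfrac18B_m+C_0E_m\big),\label{eq:B}\\
\dot d_m&\lesssim w_m\big(A_m^{1/2}+F_m/U_m\big),\label{eq:d}\\
\dot\cR&\lesssim w_nr_{n+1}+Z\cR^3r_n^{-8}.\label{eq:R}
\end{align}
For $1\le m\le n$ we have $|b_m|\le B_m$ and
\begin{align}
\tfrac d{dt}B_m^2&\le w_m\Big(\tfrac14|b_m|^2+\tfrac1{16}\big(B_m^2-|b_m|^2\big)+C_0B_mE_m\Big),\label{eq:Bfine}\\
\dot b_m&=w_m\Big(\mu b_m+c_1\sum_{l>m}Q_l+O\big(A_m(B_m+F_m)+\eps Z\big)\Big),\label{eq:b}\\
Q_m&=c_2b_m+O\Big(\big(B_m^2-|b_m|^2\big)^{1/2}+(A_m+\eps)B_m\Big).\label{eq:Q}
\end{align}
\end{fact}

Note also that $\sum_{l>n}|Q_l|\le D$, directly from the definitions.

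The exact constant in (\ref{eq:B}) matters. It equals $\re\mu$, so no part of a disturbance grows faster than the unstable mode. This lets level $n$ outrun the outer levels, although their vorticity is smaller only by factors $1+\delta$.

\begin{proof}[Proof of Proposition \ref{prop:cascade}]
We prove, by downward induction on $n$, that the following holds at time $t_{n+1}$:
\begin{equation}\tag{$H_n$}
\begin{gathered}
|b_n|\ge\frac{U_{n+1}}\eta,\qquad B_n\le\frac{C_*U_{n+1}}\eta,\qquad\sum_{m<n}B_m\le\Lambda|b_n|,\\
\cR\le2r_{n+1},\qquad d_m\le\eps+2\rho^{\,n+1-m}\quad(m\le n).
\end{gathered}
\end{equation}
For the datum (\ref{eq:seed}) one computes $h_{N,+}=sr_N^2/2$ and $P_{N,+}=\pi s^2r_N^4$. So $b_N=U_{N+1}/\eta$ and $B_N=\sqrt2\,b_N$. The other $B_m$ vanish, and $d_N\le\eps+s$. Thus $(H_N)$ holds at $t_{N+1}=0$.

Assume $(H_n)$. We use the time variable $\tau=w_n(t-t_{n+1})$, denote $\frac d{d\tau}$ by a prime, and write $b=b_n$ and $\alpha=|a_n|$. Let $[0,\tau_*]$ be the largest interval on which
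\begin{equation}\label{eq:boot}
\begin{gathered}
\alpha\le\eta,\qquad|b|\ge\tfrac12|b(0)|e^{\tau/9},\qquad B_n\le2C_*|b|,\qquad Z\le\Lambda^3|b|,\\
\cR\le\sqrt{r_nr_{n+1}},\qquad d_m\le\tfrac1{20}\quad(m\le n).
\end{gathered}
\end{equation}
All these inequalities are strict at $\tau=0$, and they imply $n$-separation. The first two give
\[
\tau_*\le9\log\big(2\eta^2U_n/U_{n+1}\big)\le54\,\ell_n .
\]
In Steps 1--5 we show that all the inequalities in (\ref{eq:boot}), except the first, remain strict on $[0,\tau_*]$.

\medskip\noindent\emph{Step 1: the debris.}
Since $Z\le\Lambda^3U_n$, the estimate (\ref{eq:R}) gives
\[
\cR'\lesssim r_{n+1}+\Lambda^3\cR^3r_n^{-2}\le(1+\Lambda^3\rho^{1/2})\,r_{n+1}\lesssim r_{n+1}.
\]
So $\cR\lesssim r_{n+1}(1+\tau)$. As $\tau\le54\ell_n$ and $\ell_n\ge\log(1/\rho)$, this is much smaller than $\sqrt{r_nr_{n+1}}=r_{n+1}e^{\ell_n/2}$. It also gives
\begin{equation}\label{eq:D}
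D\lesssim U_{n+1}(1+\tau)^4\lesssim\eta\,e^{-\tau/10}|b| .
\end{equation}

\medskip\noindent\emph{Step 2: growth of level $n$.}
By (\ref{eq:boot}), (\ref{eq:D}) and $\eps\Lambda^3=\delta^3$,
\begin{equation}\label{eq:E}
E_n\lesssim\big(\alpha+\eta e^{-\tau/10}+\delta^3\big)|b|\lesssim\eta|b| .
\end{equation}
By (\ref{eq:b}), $b'=\mu b+O(E_n)$. Hence $\frac19\le(\log|b|)'\le\frac17$. This improves the second inequality in (\ref{eq:boot}), and shows that
\begin{equation}\label{eq:alpha}
\int_0^{\tau_*}\alpha\,d\tau\lesssim\eta,\qquad\int_0^{\tau_*}\alpha^{1/2}\,d\tau\lesssim\eta^{1/2}.
\end{equation}
Integrating $b'/b$ with the sharper bound in (\ref{eq:E}), we get for $0\le\sigma\le\tau\le\tau_*$
\begin{equation}\label{eq:growth}
b(\sigma)=b(\tau)\exp\Big(-\mu(\tau-\sigma)+O\big(\eta+\delta^3(\tau-\sigma)\big)\Big).
\end{equation}

\medskip\noindent\emph{Step 3: the unstable mode dominates.}
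Let $S=B_n^2/|b|^2-1\ge0$. By (\ref{eq:Bfine}) and (\ref{eq:E}),
\[
S'\le\tfrac14+\tfrac1{16}S-\tfrac14(1+S)+O(\eta)=-\tfrac3{16}S+O(\eta).
\]
Therefore
\begin{equation}\label{eq:S}
S\le(C_*^2-1)e^{-3\tau/16}+O(\eta).
\end{equation}
This improves the third inequality in (\ref{eq:boot}). Together with (\ref{eq:D}), it gives
\begin{equation}\label{eq:G}
G:=B_n+D+\eps Z\le\big(2+C_*e^{-\tau/11}\big)|b| .
\end{equation}

\medskip\noindent\emph{Step 4: the outer levels.}
For $m<n$ we have
\begin{equation}\label{eq:outer}
A_m\le Z/U_m\le\Lambda^3\rho^{4(n-m)}\alpha\le\eps,
\end{equation}
so $E_m\le2F_m$, where $F_m=G+\sum_{m<l<n}B_l$. Define
\[
\kappa_j=\delta^{3\min(j-1,J)},\qquad Y=\sum_{m<n}\kappa_{n-m}B_m .
\]
These weights satisfy
\[
\sum_{j>k}\kappa_j(1+\delta)^{-j}\le\delta^2\kappa_k\quad(k\ge1),\qquad\sum_{j\ge1}\kappa_j(1+\delta)^{-j}\le2 .
\]
Indeed, for $k\le J$ the first bound follows from $\kappa_j\le\delta^3\kappa_k$, and for $k>J$ it follows from $(1+\delta)^{-k}\le\delta^3$. The second follows from the case $k=1$. Since $w_m/w_n\le(1+\delta)^{m-n}$, summing (\ref{eq:B}) gives
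\[
Y'\le\Big(\frac1{8(1+\delta)}+2C_0\delta^2\Big)Y+4C_0G\le\Big(\frac18-\frac\delta{10}\Big)Y+4C_0G .
\]
By (\ref{eq:growth}), $|b(\sigma)|\le2|b(\tau)|e^{-(\frac18-\frac\delta{20})(\tau-\sigma)}$. Also $Y(0)\le\Lambda|b(0)|$. Gronwall's inequality and (\ref{eq:G}) now give
\begin{equation}\label{eq:Y}
\frac Y{|b|}\le2\Lambda e^{-\delta\tau/20}+8C_0\int_0^\tau e^{-\delta(\tau-\sigma)/20}\big(2+C_*e^{-\sigma/11}\big)\,d\sigma\le2\Lambda e^{-\delta\tau/20}+\frac{350\,C_0}\delta .
\end{equation}
Hence $Z\le\delta^{-3J}Y+B_n+D\lesssim\Lambda^2|b|$, which improves the fourth inequality in (\ref{eq:boot}).

\medskip\noindent\emph{Step 5: the edges stay in place.}
By (\ref{eq:d}) and (\ref{eq:E}), $d_n'\lesssim\alpha^{1/2}$. By (\ref{eq:alpha}), $d_n$ increases by $O(\eta^{1/2})$ in total. For $m<n$, (\ref{eq:d}) and (\ref{eq:outer}) give $d_m'\lesssim\Lambda^{3/2}\rho^{2(n-m)}\alpha^{1/2}$. So $d_m$ increases by at most $\rho^{n-m}$, and
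\begin{equation}\label{eq:dnew}
d_m\le\eps+2\rho^{\,n-m}\qquad(m<n).
\end{equation}
This improves the last inequality in (\ref{eq:boot}).

We conclude that $\alpha(\tau_*)=\eta$, and we let $t_n$ be the corresponding time. Since $(\log|b|)'\le\frac17$,
\[
\tau_*\ge7\log\frac{\eta^2U_n}{C_*U_{n+1}}\ge\ell_n\ge\log\frac1\rho .
\]
If $n=1$ we are done. Otherwise we must verify $(H_{n-1})$.

\medskip\noindent\emph{Step 6: resonance.}
Let $L=\delta^{-2}$. As $\rho$ is small, the interval $[\tau_*-L,\tau_*]$ lies so far from $\tau=0$ that the decaying terms in (\ref{eq:D}), (\ref{eq:S}) and (\ref{eq:Y}) are negligible on it. There we have
\begin{equation}\label{eq:late}
S\lesssim\eta,\qquad D\lesssim\eta|b|,\qquad|b_{n-1}|\le B_{n-1}\le Y\le\frac{C_*}\delta|b| .
\end{equation}
By (\ref{eq:Q}), $Q_n=c_2b\,(1+O(\eta^{1/2}))$ on this interval. So (\ref{eq:b}), with $m=n-1$, becomes
\[
b_{n-1}'=\frac\mu{1+\delta}\,b_{n-1}+\frac{17}{16}\,b\,\big(1+O(\eta^{1/2})\big).
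\]
We apply Duhamel's formula on $[\tau_*-L,\tau_*]$. By (\ref{eq:growth}), $b(\tau_*-\sigma)=b(\tau_*)e^{-\mu\sigma}(1+O(\eta))$ for $0\le\sigma\le L$. Using (\ref{eq:late}) for the initial value, we obtain
\begin{align*}
\frac{b_{n-1}(\tau_*)}{b(\tau_*)}&=O\big(\delta^{-1}e^{-1/(9\delta)}\big)+\frac{17}{16}\int_0^L\exp\Big(-\frac{\mu\delta\sigma}{1+\delta}\Big)\big(1+O(\eta^{1/2})\big)\,d\sigma\\
&=\frac{17}{16\,\mu\,\delta}\big(1+O(\eta^{1/2})\big).
\end{align*}
Since $17/(16|\mu|)>2$ and $|b(\tau_*)|=\eta U_n$, it follows that at time $t_n$
\[
|b_{n-1}|\ge\frac{|b|}\delta=\frac{U_n}\eta .
\]
By (\ref{eq:late}), at the same time,
\[
B_{n-1}\le\frac{C_*U_n}\eta,\qquad\sum_{m<n-1}B_m\le\delta^{-3J}Y\le\Lambda|b_{n-1}| .
\]
Level $n$ now joins the debris. It lies in $\{|z|\le2r_n\}$ because $d_n\le\frac1{20}$, and so does the older debris. Together with (\ref{eq:dnew}), this is $(H_{n-1})$.
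\end{proof}

\subsection{Uniqueness below the threshold}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
The velocity of $\bar\omega$ is $\bar u=i\,\Omega(|z|)z$ (near its support, extended by zero on $\T^2$), where $2\Omega(r)$ is the average of $\bar\omega$ over $\{|z|<r\}$. So $|\nabla\bar u|\lesssim|\bar\omega|+|\Omega|$. Hardy's inequality in the variable $r^2$ gives $\|\nabla\bar u\|_{L^p}\lesssim\|\bar\omega\|_{L^p}$, uniformly in $p\ge2$.

Let $u$ be the velocity of another weak solution, and let $v=u-\bar u$. On bounded time intervals, $v$ is bounded in $L^2\cap L^\infty$. (On $\R^2$ this uses that the two vorticities have the same integral.) Put $\mathcal E=\|v\|_{L^2}^2$. The energy identity for the difference and H\"older's inequality give, for every $p\ge2$,
\[
\dot{\mathcal E}\le2\int|\nabla\bar u||v|^2\le C\,\Theta(p)\,\mathcal E^{1-1/p},
\]
where $C$ depends on the solutions but not on $p$. While $0<\mathcal E<e^{-2}$, we choose $p=q:=\log(1/\mathcal E)$ and obtain $\dot q\ge-eC\,\Theta(q)$. Since $\int^\infty dq/\Theta(q)=\infty$, the function $q$ cannot come down from $+\infty$ in finite time. As $\mathcal E(0)=0$, we get $\mathcal E\equiv0$.
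\end{proof}

\appendix

\section{Local analysis}\label{sec:local}

In this appendix we prove Fact \ref{fact:ring}. We assume throughout that the solution is $n$-separated.

\subsection{One edge}

For an edge $e$ of level at most $n$, define its angular profile and the Fourier coefficients of that profile by
\[
p_e(\theta)=\int_0^\infty f_e(re^{i\theta})\,r\,dr,\qquad h_{e,j}=\frac1{2\pi}\int_0^{2\pi}e^{ij\theta}p_e(\theta)\,d\theta .
\]
Thus $h_e=h_{e,4}$. By symmetry and conservation of area, $h_{e,j}=0$ unless $j$ is a nonzero multiple of $4$.

\begin{lem}\label{lem:edge}
We have
\[
4\pi\sum_{j\ge1}|h_{e,j}|^2\le P_e,\qquad\|f_e\|_{L^1}\lesssim P_e^{1/2},\qquad\int\big||z|-R_e\big|\,|f_e|\lesssim\frac{P_e}{R_e}+\eps R_eP_e^{1/2}.
\]
\end{lem}

\begin{proof}
We drop the index $e$. For $0<c<1$, the set $\{\bar g>c\}$ is a disc of some radius $R_c$ with $|R_c-R|\le\eps R$, and $\{g>c\}$ has the same area. Let $\Sigma_c$ be the symmetric difference of these two sets. By the layer-cake formula,
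\begin{equation}\label{eq:layer}
P=\int_0^1\int_{\Sigma_c}\big||z|^2-R_c^2\big|\,dc .
\end{equation}
On the ray of angle $\theta$, use the variable $\xi=|z|^2/2$. Let $\lambda_c^+(\theta)$ and $\lambda_c^-(\theta)$ be the $d\xi$-measures of the parts of $\Sigma_c$ outside and inside the circle $|z|=R_c$. The integral of $|2\xi-R_c^2|$ over these parts is smallest when they are intervals adjacent to the circle. So
\[
P\ge\int_0^1\int_0^{2\pi}\big((\lambda_c^+)^2+(\lambda_c^-)^2\big)\,d\theta\,dc .
\]
Since $p=\int_0^1(\lambda_c^+-\lambda_c^-)\,dc$, Jensen's inequality gives $\int_0^{2\pi}p^2\,d\theta\le P$. By Parseval, this is the first claim.

Next, $|f|\le\int_0^1\mathbf 1_{\Sigma_c}\,dc$, and the second claim follows by Cauchy--Schwarz. The third follows from the second, (\ref{eq:layer}), and $||z|-R|\le||z|-R_c|+\eps R$.
\end{proof}

In particular, $w_lr_l^4\|f_e\|_{L^1}\lesssim B_l$ for each edge $e$ of level $l\le n$.

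\subsection{The velocity near one level}

By Lemma \ref{lem:multipole}(3), with $f_0$ the sum of $w_e\bar g_e$ over the levels $\le n$, the velocity is $u=K\omega^N+H$ with $|H(z)|\lesssim Z|z|^3$.

We first prove (\ref{eq:R}). Consider a point with $|z|=\cR$. Radial vorticity produces no radial velocity. The debris produces a velocity of size $O(\sum_{l>n}w_lr_l)=O(w_nr_{n+1})$, because $|\omega_l|\le w_l$ and $\|\omega_l\|_{L^1}\lesssim w_lr_l^2$. By Lemma \ref{lem:multipole}(2), the terms $w_eKf_e$ and $H$ contribute $O(Z\cR^3r_n^{-8})$. This proves (\ref{eq:R}).

Now fix $m\le n$. On the annulus $\{r_m/2\le|z|\le2r_m\}$, write
\begin{equation}\label{eq:split}
u=i\,\Omega(|z|)z+\sum_{e\text{ in level }m}w_eKf_e+v^{\rm in}+v^{\rm out}.
\end{equation}
The terms are as follows.
\begin{itemize}
\item The first term is the velocity of all the $w_e\bar g_e$ of level $\le n$, plus that of a point vortex at $0$ carrying the circulation of the debris.
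\item $v^{\rm in}$ is the remaining velocity produced by the levels $l>m$.
\item $v^{\rm out}$ is the sum of $H$ and the terms $w_eKf_e$ of the levels $l<m$.
\end{itemize}
Each term is divergence-free. By Lemmas \ref{lem:multipole} and \ref{lem:edge},
\begin{equation}\label{eq:ext}
|v^{\rm in}|\lesssim r_m^{-5}\Big(D+\sum_{m<l\le n}B_l\Big),\qquad|v^{\rm out}|\lesssim r_m^{-5}\rho^8Z .
\end{equation}
So $v=v^{\rm in}+v^{\rm out}$ satisfies $|v|\lesssim r_m^{-5}F_m$.

The remaining claims of Fact \ref{fact:ring} are invariant under scaling of space and time. From now on we normalize $r_m=w_m=1$, so that $U_m=1$, and we drop the index $m$. Thus $B=A$ and $b=a$. By Lemma \ref{lem:edge},
\begin{equation}\label{eq:small}
\|f_e\|_{L^1}\lesssim A,\qquad\int\big||z|-R_e\big|\,|f_e|\lesssim(A+\eps)A .
\end{equation}
In particular, $|Kf_e|\lesssim A^{1/2}$. By (\ref{eq:split}), the radial velocity on $\cA_e$ is $O(A^{1/2}+F)$. Since $\supp\nabla g_e$ is transported by the flow, this proves (\ref{eq:d}).

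For $m\ge1$ we label the two edges by $\pm$. The angular velocity of the sharp annulus $\mathbf 1_{\{1<|z|<\sqrt2\}}$ is a Lipschitz function, equal to $0$ at $|z|=1$ and to $\frac14$ at $|z|=\sqrt2$. Smoothing the edges changes it by $O(\eps)$. The inner levels and level $0$ add $O(\rho^2)$, and the other outer levels add nothing. Therefore
\begin{equation}\label{eq:Omega}
\Omega(|z|)=\Omega_\pm+O\big(\big||z|-R_\pm\big|+\eps\big)\quad\text{on }\cA_\pm,\qquad\Omega_-=0,\quad\Omega_+=\tfrac14 .
\end{equation}

\subsection{Angular momentum}

Since $g_e$ is transported, $\dot P_e=2\int(z\cdot u)\,g_e$. The kernel of $z\cdot Kg$ is
\begin{equation}\label{eq:kernel}
\Gamma(z,\zeta)=\frac1{2\pi}\re\frac{i\bar z}{\bar z-\bar\zeta}=-\Gamma(\zeta,z),\qquad\Gamma(z,\zeta)=\frac1{2\pi}\re\Big(i\sum_{j\ge1}\big(\bar\zeta/\bar z\big)^j\Big)\quad(|\zeta|<|z|).
\end{equation}
By antisymmetry, $\int(z\cdot Kg_e)\,g_e=0$: an edge exerts no torque on itself. Also $\int(z\cdot V)\,\bar g_e=0$ for every divergence-free $V$, because $\bar g_e$ is radial. Hence
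\[
\dot P_e=2\int z\cdot(u-w_eKg_e)\,f_e .
\]
For level $0$, (\ref{eq:split}) now gives $\dot P_e=O(AF)$, and (\ref{eq:B}) follows. For $m\ge1$ it gives
\[
\dot P_\pm=-2\iint\Gamma(z,\zeta)f_+(z)f_-(\zeta)+O(AF).
\]
The kernel is smooth on $\cA_+\times\cA_-$. By (\ref{eq:small}), we may project $z$ and $\zeta$ radially onto the circles of radii $\sqrt2$ and $1$, at a cost $O((A+\eps)A^2)$. Note that $(A+\eps)A\lesssim E$, because $\eps A\le\eps Z\le F$. Using the series in (\ref{eq:kernel}) and $A^2=(P_++P_-)/4\pi$, we get
\begin{equation}\label{eq:torque}
\frac d{dt}A^2=2\sum_{j=4,8,\dots}2^{-j/2}\im\big(h_{+,j}\overline{h_{-,j}}\big)+O(AE).
\end{equation}

Besides $a=(h_++ih_-)/\sqrt2$, introduce $\tilde a=(h_+-ih_-)/\sqrt2$. Then
\[
|a|^2+|\tilde a|^2=|h_+|^2+|h_-|^2,\qquad|a|^2-|\tilde a|^2=2\im\big(h_+\overline{h_-}\big).
\]
By Lemma \ref{lem:edge},
\begin{equation}\label{eq:parseval}
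|\tilde a|^2+\sum_{j\ge8}\big(|h_{+,j}|^2+|h_{-,j}|^2\big)\le A^2-|a|^2 .
\end{equation}
In particular $|a|\le A$. The term $j=4$ in (\ref{eq:torque}) equals $\frac14(|a|^2-|\tilde a|^2)$. By (\ref{eq:parseval}), the other terms add up to at most $\frac1{16}(A^2-|a|^2)$. This proves (\ref{eq:Bfine}), and (\ref{eq:B}) follows from it.

Similarly, by (\ref{eq:small}),
\[
Q_m=\int z^4(f_+-f_-)=2\pi(4h_+-h_-)+O((A+\eps)A),
\]
and $2\pi(4h_+-h_-)=\sqrt2\,\pi\big((4+i)a+(4-i)\tilde a\big)$. Together with (\ref{eq:parseval}), this proves (\ref{eq:Q}).

\subsection{The unstable mode}

It remains to prove (\ref{eq:b}). Let $\phi$ be $e^{4i\theta}$ times a fixed smooth radial cutoff, which is supported in $\{\frac12<|z|<2\}$ and equals $1$ on $\cA_+\cup\cA_-$. Then $2\pi h_e=\int\phi\,g_e$, so
\[
2\pi\dot h_e=\int g_e\,u\cdot\nabla\phi .
\]
Write $g_e=\bar g_e+f_e$. By (\ref{eq:split}), $u=i\Omega z+V$ with $V=Kf_+-Kf_-+v$. This gives four terms.

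\begin{enumerate}
\item The term with $\bar g_e$ and $i\Omega z$ vanishes, since $(i\Omega z)\cdot\nabla\phi=4i\Omega\phi$ has angular mean zero.

\item The term with $f_e$ and $i\Omega z$ equals $2\pi\cdot4i\Omega_eh_e+O((A+\eps)A)$, by (\ref{eq:small}) and (\ref{eq:Omega}).

\item The term with $f_e$ and $V$ is $O(A^2+AF)$. Indeed, after symmetrizing in the two variables, $\int f_e\,Kf_e\cdot\nabla\phi$ has a bounded kernel, because $\nabla\phi$ is Lipschitz. The kernel between the two edges is bounded as well, and $|v|\lesssim F$.

\item The term with $\bar g_e$ and $V$ equals $-\int\phi\,V\cdot\nabla\bar g_e$. This is $2\pi$ times the average of
\[
I_V(r)=\frac1{2\pi}\int_0^{2\pi}e^{4i\theta}\,(z\cdot V)(re^{i\theta})\,d\theta
\]
with respect to the probability measure $-\partial_r\bar g_e\,dr$, which is supported where $|r-R_e|\le\eps R_e$.
\end{enumerate}

To compute the last term, we use (\ref{eq:kernel}). For any bounded, compactly supported $f$ it gives
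\[
I_{Kf}(r)=-\frac i{4\pi}\int\min\Big(\frac r{|\zeta|},\frac{|\zeta|}r\Big)^4\,\frac{\zeta^4}{|\zeta|^4}\,f(\zeta).
\]
For $f=f_{e'}$, with $e'$ an edge of our level, the minimum is Lipschitz in $r$ and $|\zeta|$. So by (\ref{eq:small}), up to an error $O((A+\eps)A)$, this equals $-\frac i2h_{e}$ if $e'=e$, and $-\frac i8h_{e'}$ if $e'\ne e$.

For the inner levels the formula is exact: $I_{v^{\rm in}}(r)=-\frac{i}{4\pi r^4}\,Q^{\rm in}$, where $Q^{\rm in}=\sum_{l>m}Q_l=O(Z)$. Finally, $I_{v^{\rm out}}=O(\eps Z)$ by (\ref{eq:ext}).

Adding the four terms, we find that up to errors $O(A(A+F)+\eps Z)$,
\begin{align*}
\dot h_+&=ih_+-\frac i2h_++\frac i8h_--\frac i{16\pi}Q^{\rm in},\\
\dot h_-&=\frac i2h_--\frac i8h_+-\frac i{4\pi}Q^{\rm in}.
\end{align*}
Therefore, up to the same errors,
\[
\dot a=\Big(\frac18+\frac i2\Big)a+\frac{4-i}{16\sqrt2\,\pi}\,Q^{\rm in}.
\]
This is (\ref{eq:b}), and the proof of Fact \ref{fact:ring} is complete. \qed

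\end{document}
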